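# Cylindrical κ-solutions, steady solitons, and noncollapsed flying wings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every dimension, that a noncompact κ-solution with positive Ricci curvature and asymptotic shrinker $\mathbb R^k\times S^m$ is a steady gradient soliton with almost linear curvature decay. We also prove that every κ-solution with this shrinker is $SO(m+1)$-symmetric. Together with the recent classification of four-dimensional steady solitons, this gives the noncompact case of Haslhofer's conjecture. In the opposite direction, we construct noncollapsed steady solitons with positive curvature operator whose curvature does not decay. Such solitons exist exactly in dimensions $n\ge6$.

## 1. Introduction

A *κ-solution* is a complete nonflat ancient Ricci flow $(M^n,g_t)_{t\le0}$ with bounded nonnegative curvature operator that is κ-noncollapsed at all scales. We call it *cylindrical* if its asymptotic shrinker is $\mathbb R^k\times(S^m/\Gamma)$ with $k\ge1$ and $m\ge2$.

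### Previous results

Three-dimensional κ-solutions were classified by Brendle [Br2] and Brendle–Daskalopoulos–Šešum [BDS]. For $k=1$ in higher dimensions, see [BN, BDNS]. Haslhofer [Ha] conjectured the full list in dimension four, where the difficult case is $\mathbb R^2\times S^2$.

Ma–Mahmoudian–Šešum [MMS] found the asymptotics of four-dimensional steady solitons with this shrinker. They assumed $O(3)$-symmetry, a critical point of the potential, and $R=O(r^{-\eta})$. Fang [F1] proved the symmetry, and Han–Hebbar–Šešum [HHS] proved decay under $\mathbb Z_2\times O(3)$-symmetry. Deng [D] and Fang [F2] then classified the four-dimensional noncollapsed steady solitons with positive curvature operator.

In higher dimensions, Xiao [X] proved $R=O(\log r/r)$ for symmetric steady solitons with $k=2$. He announced the removal of the symmetry assumption in that case and asked about general $k$.

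These results for $k\geq 2$ all assume that the flow is a soliton. For general cylindrical flows, Bamler–Lai [BL] obtained asymptotic expansions and classified the κ-solutions with dominant linear mode. They left the case of dominant quadratic mode open.

### New results

**Theorem A.** *A noncompact cylindrical κ-solution with $\operatorname{Ric}>0$ is a steady gradient soliton, $\operatorname{Ric}=\nabla^2f$. The potential has a critical point $p$, the asymptotic cone is a ray, and for every $\varepsilon>0$,*
$$\operatorname{diam}\{f=s\}=O(s^{1/2+\varepsilon}),\qquad R=O\big(d(p,\cdot)^{-1+\varepsilon}\big).$$

The assumption $\operatorname{Ric}>0$ only removes the Euclidean factor from the universal cover.

**Theorem B.** *A κ-solution, compact or not, with asymptotic shrinker $\mathbb R^k\times S^m$ admits an isometric $SO(m+1)$-action with principal orbit $S^m$.*

**Corollary C.** *The universal cover of a noncompact four-dimensional κ-solution either splits off a line or is a steady soliton as in Theorem A. Hence, by [Br2, BDS, D], it is one of the following, up to scaling and time translation:*

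- *$\mathbb R^2\times S^2$ or $\mathbb R\times S^3$;*
- *the product of $\mathbb R$ with Perelman's oval or with the three-dimensional Bryant soliton;*
- *the four-dimensional Bryant soliton or one of Lai's solitons [L].*

This is the noncompact case of [Ha, Conjecture 1.3]. The preprint [D] is used only to identify the solitons in the last item.

One might expect all noncollapsed positively curved steady solitons to behave as in Theorem A. They do not.

**Theorem D.** *Let $k\ge2$, $m_1,\dots,m_k\ge2$ and $n=\sum(m_i+1)$. Let $A$ be a positive definite symmetric $k\times k$ matrix with $A_{ij}\le0$ for $i\ne j$. There is a κ-noncollapsed steady gradient soliton on $\mathbb R^n$, invariant under $G=\prod O(m_i+1)$, with $\operatorname{Rm}\ge0$, $\operatorname{Ric}>0$ and the following properties.*

1. *Its scalar curvature does not tend to zero at infinity.*
2. *Its asymptotic shrinker is $\mathbb R^k\times S^{m_1}\times\dots\times S^{m_k}$.*
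3. *Its asymptotic cone is $[0,\infty)^k$ with the inner product $A^{-1}$.*
4. *If $A$ is irreducible, then $\operatorname{Rm}>0$.*

Thus every simplicial cone with nonobtuse dihedral angles occurs. For $k=2$ we obtain, in every dimension $n\ge6$, noncollapsed flying wings with $\operatorname{Rm}>0$ and any opening angle in $(0,\pi/2)$. Other positively curved steady solitons were constructed in [L, CLL, LP] by prescribing curvature at the tip. Those of [LP] have $O(p)\times O(q)$-symmetry, and we do not know whether any of them belong to our family.

**Corollary E.** *A κ-noncollapsed steady gradient soliton with $\operatorname{Rm}>0$ whose curvature does not tend to zero at infinity exists in dimension $n$ if and only if $n\ge6$.*

We do not prove uniqueness of the compact solutions or of the higher-dimensional solitons. We also do not obtain the sharp logarithmic decay rate.

### Method

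The coordinates of $\mathbb R^k$ extend to ancient caloric functions on $M$, and their Hessians solve the Lichnerowicz heat equation. If one of these Hessians equals $\operatorname{Ric}$, the flow is a steady soliton. Otherwise the spheres bend inward in every direction, and the second variation formula forces $M$ to be compact.

The main analytic task is to prevent solutions of the Lichnerowicz equation from concentrating where the curvature is high. Proposition 3.2 does this without classifying those regions.

We borrow three ideas: weighting by a power of $R$ larger than one (Bamler–Kleiner [BK]), three-circles arguments (as in Colding–Minicozzi [CM]), and improving approximate Killing fields by taking brackets (Brendle [Br1, Br2]).

## 2. Preliminaries

**Compactness.** Hamilton's Harnack inequality gives $\partial_tR\ge0$. Call a flow a *generalized κ-solution* if the trace Harnack inequality is assumed in place of bounded curvature. Pointed generalized κ-solutions with $R(x,0)=1$ form a smoothly compact class ([P, §11], [C+, Ch. 20]). Consequently
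$$|\nabla R^{-1/2}|+|\partial_tR^{-1}|\le C,\qquad R(x,t)\le r^{-2}\ \Rightarrow\ R\le C(D)r^{-2}\text{ on }B_t(x,Dr).\tag{2.1}$$

**Heat kernels.** Let $\Box=\partial_t-\Delta$. Write $P_{s,t}\varphi(x)=\int\varphi\,d\nu_{x,t;s}$ for the heat propagator, with $d\nu_{x,t;s}=e^{-F}dV_s$ and $\lambda=t-s$. By [B1], and [B2, App. A] in the noncompact case,
$$\iint d_s^2\,d\nu_{x,t;s}\,d\nu_{y,t;s}\le d_t^2(x,y)+C_n\lambda,\qquad\int(|\nabla F|^2+R)\,d\nu_{x,t;s}\le\frac n{2\lambda}.\tag{2.2}$$
Since $\operatorname{Ric}\ge0$, the function $d_t(x,\cdot)$ is 1-Lipschitz for $g_s$. Integration by parts therefore bounds the $s$-derivative of $\int d_t(x,\cdot)\,d\nu_{x,t;s}$ by $\sqrt{n/2\lambda}$. Using also $d_s\ge d_t$, we obtain
$$\int d_t(x,\cdot)\,d\nu_{x,t;s}\le C\sqrt\lambda,\qquad\Big|\iint d_s\,d\nu_{x,t;s}\,d\nu_{y,t;s}-d_t(x,y)\Big|\le C\sqrt\lambda.\tag{2.3}$$
A *center* of $(x,t)$ at time $s$ is a point $z$ with $\int d_s^2(z,\cdot)\,d\nu_{x,t;s}\le C_n\lambda$. Centers exist, and (2.1)–(2.3) give
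$$d_t(x,z)\le C\sqrt\lambda,\qquad c\sqrt\lambda\le R(z,s)^{-1/2}\le R(x,t)^{-1/2}+C\sqrt\lambda.\tag{2.4}$$

**Factors.** Consider a limit of rescalings of a κ-solution, normalized by $R(x_j,0)=1$. By the strong maximum principle [H1], its universal cover splits for all $t\le0$ along the de Rham decomposition at time $0$.

Each nonflat factor $M_1$ is a generalized $\kappa'$-solution. Indeed, the matrix Harnack inequality passes to limits and to factors. For noncollapsing, suppose $|\operatorname{Rm}|\le r^{-2}$ on $B_t(y,r)\subset M_1$. Then $R\le Cr^{-2}$ on this set at all earlier times. By (2.4), the complementary factor contains an $r$-ball at time $t-r^2$ on which $R\le Cr^{-2}$. Noncollapsing of the product at that time, Bishop's inequality and bounded volume distortion give $\operatorname{vol}B_t(y,r)\ge cr^{\dim M_1}$.

**Shrinkers.** On a κ-solution, the entropy $\mathcal W_{x,t}(\lambda)$ of the heat kernel is monotone in $\lambda$ and uniformly bounded [Z]. Consider rescalings with base points $(x_j,0)$ such that $R(x_j,0)\ge1$ and
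$$\mathcal W_{x_j,0}(1/D)-\mathcal W_{x_j,0}(D)\to0\quad\text{for every }D.\tag{2.5}$$
By (2.1)–(2.4), the flows pointed at centers subconverge smoothly on $t<0$, together with their kernels. By Perelman's monotonicity formula the limit is a nonflat gradient shrinker with singular time $0$.

By [MW], this shrinker is $(\mathbb R^l\times N)/\Gamma$. Here $N$ is a compact simply connected symmetric space, and $\Gamma\subset O(l)\times\operatorname{Isom}N$ is finite and acts freely. In particular,
$$\operatorname{Ric}=\Pi/(2|t|)\quad\text{for a parallel orthogonal projection }\Pi\ne0.$$
Noncollapsing bounds $|\Gamma|$, so only finitely many shrinkers occur. For a fixed base point, continuity in the scale then shows that all blow-down sequences have the same limit. This limit is the asymptotic shrinker.

**Linear equations.** Let $D_t$ be the Uhlenbeck time derivative. On symmetric 2-tensors, let $Lh=D_th-\Delta h-2\operatorname{Rm}(h)$ be the Lichnerowicz heat operator, and let $\mathcal P_{s,t}$ be its propagator on bounded tensors. Since $h\ge0$ implies $\operatorname{Rm}(h)\ge0$, the propagator preserves nonnegativity. We use the standard identities (see [CH, Br2])
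$$L\operatorname{Ric}=0,\qquad Lg=-2\operatorname{Ric},\qquad\mathcal P_{s,t}g=g+2(t-s)\operatorname{Ric},\qquad L\nabla^2u=\nabla^2\Box u.$$
If a vector field satisfies $D_tV=\Delta V$, then $\Box|V|\le0$ and $L(\mathcal L_Vg)=0$. Gradients of caloric functions satisfy this equation.

## 3. An estimate on arbitrary κ-solutions

Fix a κ-solution and put $\Theta=\operatorname{Ric}-\frac1{2n}Rg$. Note that $H\ge0$ and $H\ge a\Theta$ together imply $H\ge a'\Theta$ for $0\le a'\le a$.

**Lemma 3.1.** *There is $\delta>0$ such that, for every $t_0<0$, the bounded solution of $LH=-\delta RH$ with $H(t_0)=g$ satisfies*
$$H\ge\delta(t-t_0)^{3/4}R^{-1/4}\Theta.$$

*Proof.* **Step 1: choice of base points.** Suppose the statement fails for $\delta_j\to0$, with solutions $H_j$, and write $\lambda=t-t_0$. Let $\Box\omega=-\delta_jR\omega$ with $\omega(t_0)=1$. Then $H_j\ge\omega g$ and $\inf\omega>0$. Also $\omega\ge1-\delta_j\lambda R$, because $\Box(\lambda R)\ge R$.

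There is therefore a largest $c_j\in(0,\delta_j)$ with $H_j\ge c_j\lambda^{3/4}R^{-1/4}\Theta$. Choose a point and a unit vector $v_j$ at which this inequality fails with $2c_j$. At that point $1-\delta_j\lambda R\le2\delta_j(\lambda R)^{3/4}$, so $\lambda R\to\infty$.

Rescale so that the point is $(x_j,0)$ with $R=1$, and multiply $H_j$ by a suitable constant. Then, for some $T_j\to\infty$,
$$H_j(v_j,v_j)\le4,\qquad\operatorname{Ric}(v_j,v_j)\ge\tfrac1{2n},\qquad H_j\ge R^{-1/4}\Theta\ \text{ for }t\in[-T_j,0].\tag{3.1}$$
Pass to a subsequence along which the monotone functions $\mathcal W_{x_j,0}$ converge pointwise. Let $z_\tau$ be a center of $(x_j,0)$ at time $-\tau$. By (2.5), if first $\tau$ and then $j$ is large, the flow near $z_\tau$ is arbitrarily close to a shrinker at scale $\sqrt\tau$.

**Step 2: propagation through the scales.** Fix $D=D(n)$ so that $B_{-\tau}(z_\tau,D\sqrt\tau)$ has heat kernel mass at least $3/4$. Let $B_\tau$ be the ball of twice that radius. Let $\zeta_\tau$ be a $C\tau^{-1/2}$-Lipschitz cutoff that is supported in $B_\tau$ and equals $1$ on the smaller ball.

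We claim that there is $\Lambda=\Lambda(n)\ge8^4$ such that, for large $\tau$, $j\ge j(\tau)$ and $a\geq 0$,
$$H_j\ge a\Theta\text{ on }B_{\Lambda\tau}\quad\Longrightarrow\quad H_j\ge\tfrac a4\Theta\text{ on }B_\tau.\tag{3.2}$$
Let $\varphi$ be the caloric extension of $\zeta_{\Lambda\tau}$. At time $-\tau$ it has heat kernel mean at least $3/4$ and Lipschitz constant at most $C(\Lambda\tau)^{-1/2}$. So $\frac12\le\varphi\le1$ on $B_\tau$ if $\Lambda$ is large.

Let $LK=-\delta_jRK$, with initial value $\zeta_{\Lambda\tau}\Theta$ at time $-\Lambda\tau$. The hypothesis of (3.2) gives $H_j\ge aK$. Rescale to $\tau=1$. Since $\pm K\le C(g+2\Lambda\operatorname{Ric})$, the tensors $K$ converge to a bounded solution on any limiting shrinker. Put $\theta=\operatorname{rank}\Pi/2n\in(0,\frac12]$. By uniqueness, this limit at time $-1$ is
$$\tfrac\varphi2\big((1-\theta)\Pi-\Lambda^{-1}\theta\,\Pi^\perp\big).$$
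On $B_1$ this is strictly greater than $\frac18\big((1-\theta)\Pi-\theta\,\Pi^\perp\big)=\frac14\Theta$, which proves (3.2).

By (3.1) and (2.4), $H_j\ge c\Lambda^{i/4}\Theta$ on $B_{\Lambda^i\tau}$ for large $j$. Applying (3.2) $i$ times gives $H_j\ge c2^i\Theta$ on $B_\tau$. Hence, for each fixed large $\tau$,
$$H_j\ge a_j\Theta\ \text{ on }B_\tau,\qquad a_j\to\infty.\tag{3.3}$$

**Step 3: the contradiction.** Pass to a limit $(M_\infty,g_t,x,v)$. On the universal cover, $v$ has a nonzero component in some nonflat irreducible factor $M_1$. Apply (2.1) on $M_1$ and use $d_0(x,z_\tau)\le C\sqrt\tau$. This shows that the scalar curvature of $M_1$ at a lift of $(z_\tau,-\tau)$ is at least $c/\tau$ for large $\tau$.

The eigenvalues of $2\tau\operatorname{Ric}$ at this point are close to $0$ or $1$. So $\Theta$ has an eigenvector $e\in TM_1$ with positive eigenvalue there. Fix such a $\tau$, large enough that $\Theta>-\frac12g$ on $B_\tau$.

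The function $\phi(s)=s/(1+s)$ is operator monotone on $(-1,\infty)$. Solve
$$(D_t-\Delta+\delta_jR)K_j=0,\qquad K_j(-\tau)=\zeta_\tau\,\phi(H_j/a_j).$$
Then $0\le K_j\le g$ and $K_j\le H_j/a_j$. A limit $K\ge0$ therefore satisfies $D_tK=\Delta K$ and $K(v,v)=0$. By the strong maximum principle, $\ker K$ is parallel at time $0$, so it contains $TM_1$. The trace of $K$ on $TM_1$ is nonnegative and caloric, and hence vanishes on $(-\tau,0]$.

On the other hand, (3.3) shows that $K_j$ dominates the solution with initial value $\zeta_\tau\phi(\Theta)$. These solutions converge locally uniformly up to the initial time. Thus $K(e,e)>0$ shortly after time $-\tau$, a contradiction. ∎

**Proposition 3.2.** *If $0\le a\le7/4$ and $\lambda R(x,t)\ge1$, then at $(x,t)$,*
$$\int_{t-\lambda}^t\mathcal P_{s,t}(R^ag)\,ds\le C\lambda^{2-a}R\,g.$$

*Proof.* Take $H$ from Lemma 3.1 with $t_0=t-2\lambda$. Duhamel's formula gives
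$$\delta\int_{t_0}^t\mathcal P_{s,t}(RH)\,ds\le g+4\lambda\operatorname{Ric}.$$
Since $\Box R^{3/4}\ge\frac3{2n}R^{7/4}$, on $[t-\lambda,t]$ we have
$$L(R^{3/4}g)\ge\tfrac1{2n}R^{7/4}g-2R^{3/4}\Theta\ge\tfrac1{2n}R^{7/4}g-C\lambda^{-3/4}RH.$$
A second application of Duhamel's formula gives
$$\tfrac1{2n}\int_{t-\lambda}^t\mathcal P_{s,t}(R^{7/4}g)\,ds\le R^{3/4}g+C\lambda^{-3/4}(g+4\lambda\operatorname{Ric})\le C\lambda^{1/4}Rg.$$
For smaller $a$, use $R^a\le\lambda^{7/4-a}R^{7/4}+\lambda^{-a}$ and the formula for $\mathcal P_{s,t}g$. ∎

## 4. Ancient solutions of the linear equations

Now let $M$ have asymptotic shrinker $\mathcal C=\mathbb R^k\times(S^m/\Gamma)$. Fix $o\in M$ and put $\nu_t=\nu_{o,0;t}$. Let $\xi\in\mathbb R^k$ be the coordinate in which the limiting Gaussian is centered at $0$. Define the parabolic distance
$$\psi(x,t)=1+\sqrt{|t|}+\int d_t(x,\cdot)\,d\nu_t.$$
By (2.1)–(2.4),
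$$|\nabla\psi|\le1,\quad|P_{s,t}\psi-\psi|\le C\sqrt{t-s},\quad P_{s,t}(\psi^2)\le C(\psi^2+t-s),\quad R^{-1/2}\le C\psi.\tag{4.1}$$
Moreover, $\psi\le C\psi(x,t)$ on the backward parabolic ball of radius $R(x,t)^{-1/2}$ about $(x,t)$. This holds because $x$ stays within $CR(x,t)^{-1/2}$ of its centers during that time. Under blow-down, $\psi$ converges to a homogeneous function comparable to $|\xi|+\sqrt{|t|}$.

In this section a *solution* is a vector field with $D_tV=\Delta V$ or a symmetric tensor with $Lh=0$. Set
$$\|V\|_r=\sup_{\psi\le r}|V|,\qquad\|h\|_r=\sup_{\psi\le r}\,(r^2R)^{-5/4}|h|,$$
and use the same notation on $\mathcal C$. In both cases $\|w\|_s\le(r/s)^{5/2}\|w\|_r$ for $s\le r$. Also $\|\operatorname{Ric}\|_r\le Cr^{-2}$.

We say that $w$ has *order at most* $\beta$ if $\|w\|_r=O(r^{\beta+\varepsilon})$ for all $\varepsilon>0$. Interior estimates at the curvature scale, together with $R\ge c\psi^{-2}$, show for $\beta\ge 0$ that
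$$V\text{ has order at most }\beta\quad\Longrightarrow\quad\mathcal L_Vg\text{ has order at most }\beta-1.\tag{4.2}$$

Given $r_j\to\infty$ and solutions $w_j$, rescale the flow by $r_j^{-2}$ and normalize $w_j$ to have pointwise norm $|w_j|/\|w_j\|_{r_j}$. A smooth subsequential limit on $\mathcal C\times(-\infty,0)$ is called a *blow-down*.

**Lemma 4.1 (no concentration).** *Suppose $0<\|w_j\|_s\le C(s/r_j)^q\|w_j\|_{r_j}$ for all $s\ge r_j$, where $q<2$. Then a blow-down exists, and every blow-down is nonzero.*

*Proof.* Existence follows from interior estimates. Rescale so that $r_j=1$ and $\|w_j\|_1=1$.

For vector fields, choose $(x,t)$ with $\psi\le1$ and $|V_j|=1$. Then $1\le\int|V_j|\,d\nu_{x,t;-2}$. By (4.1), the region $\psi>D$ contributes at most $CD^{q-2}$. So the limit is nonzero.

For tensors, let
$$N=\sup|h_j|R^{-5/4}(1+\psi)^{-5},$$
so that $c\le N\le C$. Choose $(x,t)$ where this quotient exceeds $N/2$. Since $q+5/2<5$, we have $\psi(x,t)\le C$. We claim that $R_0=R(x,t)$ is bounded.

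Suppose instead that $R_0\to\infty$. Fix a large $\Lambda$ and put $\lambda=\Lambda/R_0$. Let $\omega$ be the caloric function on $[t-\lambda,t]$ with initial value $1+\psi$. Then $|\nabla\omega|\le1$, and $\omega/(1+\psi)\to1$ uniformly by (4.1). Interior estimates give $|\nabla h_j|\le CNR^{7/4}\omega^5$. So $\tilde h=\omega^{-5}h_j$ satisfies
$$|\tilde h|\le CNR^{5/4},\qquad|L\tilde h|\le CNR^{7/4}.$$
Apply Duhamel's formula from time $s$ and average over $s\in[t-\lambda,t]$. Proposition 3.2 gives
$$|\tilde h|(x,t)\le CN\big(\lambda^{-1/4}+\lambda^{1/4}\big)R_0=CNR_0^{5/4}\big(\Lambda^{-1/4}+\Lambda^{1/4}R_0^{-1/2}\big).$$
For large $\Lambda$ and $j$, this contradicts the choice of $(x,t)$.

Thus $c\le R_0\le C$ and $|h_j|(x,t)\ge c$. A center $z$ of $(o,0)$ at time $t$ lies at bounded distance from $x$, so $R(z,t)\le C$ by (2.1). Then (2.4) gives $t\le-c$. Hence $(x,t)$ stays in a compact part of $\mathcal C\times(-\infty,0)$, and the limit is nonzero. ∎

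**Lemma 4.2.** *A solution on $\mathcal C$ with $\|w\|_s=O(s^\alpha)$ as $s\to\infty$ is a finite sum of homogeneous solutions $w_\beta$ of degrees $\beta\le\alpha$, and $\|w\|_s\asymp\sum s^\beta\|w_\beta\|_1$. The possible degrees form a discrete set. Moreover:*

- *(a) Vector fields of degree $\le0$ are the constant fields on $\mathbb R^k$. For trivial $\Gamma$, those of degree $\le1$ include, at $t=-1$, all affine fields on $\mathbb R^k$ and all conformal fields on $S^m$.*
- *(b) Tensors of degree $\le-1$ have the form $(a+b\cdot\xi)\operatorname{Ric}$. The two terms have degrees $-2$ and $-1$.*
- *(c) At $t=-1$, tensors of degree $\le0$ have the form $c(\xi)\Pi+Y\Pi+B$. Here $c$ is a polynomial, $Y$ is a first spherical harmonic, and $B$ is a constant form on $\mathbb R^k$.*

*Proof.* Expand $w$ in the Gaussian $L^2$ space, using Hermite polynomials in $\xi/\sqrt{|t|}$ and eigensections on the sphere. Each coefficient is a multiple of some power $|t|^{\beta/2}$. The $L^2$ norm is $O(|t|^{\alpha/2})$, so the terms with $\beta>\alpha$ vanish. The norm comparison follows from scaling and finite dimensionality.

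Let $l$ be the Hermite degree. For multiples of $\Pi$ with spherical harmonic degree $i$,
$$\beta=l-2+\frac{i(i+m-1)}{m-1}.$$
For all other tensor components, and for vector fields, $\beta\ge l$. Equality holds only for components that are tangent to $\mathbb R^k$ and constant on the sphere. Rotations of $S^m$ have degree $1$, and conformal gradient fields have degree $1/(m-1)$. ∎

**Lemma 4.3 (doubling).** *Let $\alpha<2$ not be a degree. There are $C$ and $r_0$ such that every ancient solution with $\|w\|_s=O(s^\alpha)$ satisfies*
$$\|w\|_s\le C(s/r)^\alpha\|w\|_r\qquad\text{for }s\ge r\ge r_0.\tag{4.3}$$

*Proof.* Otherwise there are $w_j$ and $r_j\to\infty$ with
$$\sup_{s\ge r_j}s^{-\alpha}\|w_j\|_s>j\,r_j^{-\alpha}\|w_j\|_{r_j}.$$
Choose $s_j\ge r_j$ at which half of the supremum is attained. Lemma 4.1 gives a nonzero blow-down $w$ at the scales $s_j$. If $s_j/r_j$ is bounded, then $\|w\|_s=0$ for some $s>0$. If $s_j/r_j\to\infty$, then $\|w\|_s\le2s^\alpha$ for all $s>0$. Both conclusions contradict Lemma 4.2. ∎

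In particular, for $\beta<2$, any sequence of nonzero ancient solutions of order at most $\beta$ has a nonzero blow-down along any $r_j\to\infty$. This blow-down has degree at most $\beta$.

**Lemma 4.4.** *For $\beta\in\{0,1\}$ there is a space $\mathcal V_\beta$ of ancient vector field solutions of order at most $\beta$, with the same dimension as the corresponding space on $\mathcal C$. We may take $\mathcal V_0=\nabla\mathcal H$, where $\mathcal H$ is a $k$-dimensional space of caloric functions vanishing at $(o,0)$.*

*Proof.* Let $T_j\to\infty$. Transplant a basis of the model space to time $-T_j$, cutting off on regions that exhaust $\mathcal C$. For $\beta=0$, cut off the coordinate functions while keeping their gradients bounded, and then take gradients. Solve forward to time $0$.

At scale $\sqrt{T_j}$ these solutions converge to the model solutions, by uniqueness. So a combination $V$ with unit coefficient vector satisfies
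$$\|V\|_{\theta\sqrt{T_j}}\le C(1+\theta)^\beta\ \text{ for all }\theta,\qquad\|V\|_{\theta\sqrt{T_j}}\ge c\theta^\beta\ \text{ for }\theta\le1,\ j\ge j(\theta).$$
Here the norms are taken over $t\ge-T_j$.

Let $\alpha>\beta$ be close to $\beta$. We claim that (4.3) holds for these solutions, uniformly for large $j$ and $r_0\le r\le\sqrt{T_j}$. Indeed, in the proof of Lemma 4.3 the displayed bounds force $r_j/\sqrt{T_j}\to0$, and then $s_j/\sqrt{T_j}\to0$. The rest of that proof is unchanged.

Now choose bases that are uniformly nondegenerate for $\|\cdot\|_{r_0}$, and let $j\to\infty$. The limits are linearly independent ancient solutions. They satisfy (4.3) for every such $\alpha$. ∎

**Lemma 4.5.** *Let $\mathcal B$ be a finite-dimensional space of ancient tensor solutions of order at most $-1$, with $\operatorname{Ric}\notin\mathcal B$. For $\varepsilon\in(0,1)$ there are $C$ and $r_1$ such that*
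$$\|h\|_s\le C(r/s)^{1+\varepsilon}\|h\|_r\qquad\text{for }h\in\mathcal B,\ r_1\le s\le r.$$
*Consequently, every blow-down of nonzero elements of $\mathcal B$ has the form $(b\cdot\xi)\operatorname{Ric}$ with $b\ne0$.*

*Proof.* Put $\alpha=-1-\varepsilon$, and choose $r_1$ so that $\|\cdot\|_{r_1}$ is a norm on $\mathcal B$. Suppose the estimate fails for $h_j$ and $r_j$, with constants tending to infinity. Choose $s_j\in[r_1,r_j]$ at which $s^{-\alpha}\|h_j\|_s$ attains half of its supremum over that interval. Then $s_j/r_j\to0$.

If $s_j\to\infty$, we obtain a nonzero blow-down with $\|h\|_s\le2s^\alpha$ for all $s>0$. This contradicts Lemma 4.2.

So we may assume $s_j$ is bounded. The normalized $h_j$ then subconverge to a nonzero $h\in\mathcal B$ with $\|h\|_s=O(s^\alpha)$. By Lemmas 4.1–4.3, every blow-down of nonzero elements of $\operatorname{span}(h,\operatorname{Ric})$ is a nonzero multiple of $\operatorname{Ric}$. But this span is two-dimensional. At each scale it therefore contains a nonzero element whose trace vanishes at a center, which is a contradiction.

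For the last assertion, a blow-down satisfies $\|h\|_s\le Cs^{-1-\varepsilon}$ as $s\to0$. This excludes the term of degree $-2$. ∎

## 5. Proof of Theorem A

### Level sets of a soliton

Let $f$ be the potential of a steady soliton with $\operatorname{Rm}\ge0$ and $\operatorname{Ric}>0$, normalized by $R+|\nabla f|^2=1$. By strict convexity, $f$ increases from $\inf f$ to $\infty$ along every nonconstant gradient line. So for a level set $\Sigma$ above $\inf f$, the complement of the critical set is diffeomorphic to $\Sigma\times\mathbb R$. The critical set has at most one point, so $\Sigma$ is connected. By the Gauss equation it has positive sectional curvature.

If $\Sigma$ is noncompact, it is diffeomorphic to $\mathbb R^{n-1}$ by the Gromoll–Meyer theorem. If $\Sigma$ is compact, then $f$ has a critical point $p$, since otherwise $M$ would have two ends and would split. In that case $\Sigma$ is a sphere.

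**Lemma 5.1.** *Suppose that each high level $\{f=s\}$ contains a point with $R\le C/s$ and has intrinsic diameter $O(s^{1/2+\varepsilon})$, for every $\varepsilon>0$. Then the conclusions of Theorem A hold.*

*Proof.* Normalize $f(p)=0$. Put $d=d(p,\cdot)\ge f$ and $e(s)=\max_{f=s}(d-f)$. Since $R$ decreases along gradient lines, the gradient line from the given point reaches level $2s$ within length $s+C$. Thus $\min_{f=2s}(d-f)\le e(s)+C$.

Hessian comparison and $\langle\nabla d,\nabla f\rangle\ge0$ show that $d$, restricted to $\{f=2s\}$, has Hessian at most $1/2s$ in the barrier sense. Starting from its minimum point, we obtain $e(2s)\le e(s)+Cs^{2\varepsilon}$. Hence $d-f=O(d^{2\varepsilon})$.

Convexity gives $|\nabla f|\ge f/d$, so $R=1-|\nabla f|^2=O(d^{-1+2\varepsilon})$. The bounds on $d-f$ and on the diameters show that the asymptotic cone is a ray. ∎

### The dichotomy

Let $M$ be as in Theorem A. Since $\operatorname{Ric}>0$, the map $u\mapsto\nabla^2u$ is injective on $\mathcal H$. We distinguish two cases.

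*Case 1: $\operatorname{Ric}\notin\nabla^2\mathcal H$.* Put $\mathcal H'=\mathcal H$ and $\Sigma_r=(M,g_{-r^2})$.

*Case 2: $\nabla^2u_0=\operatorname{Ric}$ for some $u_0\in\mathcal H$.* Then $M$ is a steady soliton. Let $\mathcal H'$ be a complement of $\mathbb Ru_0$, and let $\Sigma_r=\{u_0(\cdot,-r^2)=0\}\subset(M,g_{-r^2})$.

**Proposition 5.2.** *In both cases, $\operatorname{diam}\Sigma_r=O(r^{1+\varepsilon})$ for every $\varepsilon>0$.*

This proves Theorem A. Case 1 is excluded because $M$ is noncompact. In Case 2, after scaling, $u_0(\cdot,t)=\Phi_t^*f+t+\text{const}$, where $\Phi_t$ is the flow of $-\nabla f$. So $\Sigma_r$ is isometric to the level $\{f=r^2+\text{const}\}$. As the proof below shows, it meets the cylindrical region, where $R\le Cr^{-2}$. Lemma 5.1 then applies.

*Proof of Proposition 5.2.* It suffices to prove the bound along a subsequence of any sequence $r\to\infty$. We work at time $-r^2$ and take $\varepsilon$ small.

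**Coordinates.** Every $u\in\mathcal H$ satisfies $\int u\,d\nu_t=0$. By Section 4, suitably normalized elements of $\mathcal H$ therefore converge to nonzero linear functions of $\xi$. In particular, we can choose $z\in\Sigma_r$ converging to a point with $\xi=0$. Also $|\nabla u|(z)\asymp\|\nabla u\|_r$, uniformly on $\mathcal H$.

Let $l=\dim\mathcal H'$. The functions in $\mathcal H$ whose gradient at $z$ is tangent to $\Sigma_r$ form an $l$-dimensional space. Choose a basis $x_1,\dots,x_l$ whose gradients at $z$ are orthonormal and diagonalize $\operatorname{Ric}$. In Case 2, also put $x_k=u_0/|\nabla u_0|(z)$. After a rotation of $\mathbb R^k$, we have $x_i/r\to\xi_i$ smoothly.

**Their Hessians.** For $i\le l$, write $x_i=x_i'+c_iu_0$ with $x_i'\in\mathcal H'$, omitting the second term in Case 1. The $x_i$ are bounded in a fixed norm on $\mathcal H$, so $|c_i|\le C$. Since $|\nabla x_i'|(z)\ge1$, (4.3) shows that the fixed norm of $x_i'$ is at least $cr^{-\varepsilon}$.

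By (4.2), Lemma 4.5 applies to $\mathcal B=\nabla^2\mathcal H'$. It gives
$$a_i:=\|\nabla^2x_i'\|_r\ge cr^{-1-2\varepsilon}.$$
In the cylindrical region $|\operatorname{Ric}|=O(r^{-2})=o(a_i)$. Hence $a_i^{-1}\nabla^2x_i\to(b_i\cdot\xi)\Pi$ smoothly, with $b_i\ne0$.

The Ricci identity $\operatorname{Ric}(\nabla u,\cdot)=\operatorname{div}\nabla^2u-d\Delta u$ now yields
$$r\,a_i^{-1}\operatorname{Ric}(\nabla x_i,\nabla x_j)(z)\to-m\,b_{ij},$$
where $b_{ij}$ is the $j$-th component of $b_i$. The left side vanishes for $j\le l$ with $j\ne i$. In Case 2 it tends to zero for $j=k$, because $\operatorname{Ric}(\nabla u_0,\cdot)=-\frac12dR=O(r^{-3})$. For $j=i$ it is nonnegative. Since $b_i\neq 0$, we conclude that $\mu_i:=-b_{ii}>0$ and
$$\nabla^2x_i=-a_i\big(\mu_i\xi_i\Pi+o(1)\big).\tag{5.1}$$
The intrinsic Hessian on $\Sigma_r$ differs from this by $O(r^{-2})$, so it also satisfies (5.1).

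**Second variation.** We now work intrinsically in $\Sigma_r$, which is complete, connected and nonnegatively curved. Let $Q\subset\Sigma_r$ be the compact subset of the cylindrical region defined by $|x_i|\le r$ for $i\le l$. It has diameter $O(r)$. If $l=0$, then $Q=\Sigma_r$ and we are done.

Otherwise, take a point at distance $D>0$ from $Q$, and let $y\in Q$ be a nearest point to it. By the Lagrange multiplier rule, a minimizing geodesic leaves $y$ with unit velocity $\sum v_i\nabla x_i$, where
$$v_ix_i(y)=|v_i|\,r,\qquad\sum|v_i|\ge\tfrac12.$$
Let $\gamma$ be a unit speed curve through $y$ in the fiber of $(x_1,\dots,x_l)$. It lies in $Q$, and $\Pi(\gamma',\gamma')\to1$. Differentiating $x_i\circ\gamma$ twice gives $\langle\nabla x_i,\nabla_{\gamma'}\gamma'\rangle=-\nabla^2x_i(\gamma',\gamma')$. The second variation formula and (5.1) then give
$$0\le\frac1D+\sum v_i\nabla^2x_i(\gamma',\gamma')\le\frac1D-\frac12\sum|v_i|\,a_i\mu_i.$$
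Therefore $D\le Cr^{1+2\varepsilon}$. ∎

## 6. Proof of Theorem B

Take $r_j\to\infty$. Identify the rescaled metrics $g_j$ at time $-1$ with metrics on growing subsets of $\mathcal C$. Let $\Omega=\{|\xi|<1\}$ and
$$E(X)=\|\mathcal L_Xg_j\|_{L^2(\Omega)}.$$
By Section 4, the space $\mathcal V_1$, with its $L^2(\Omega)$ inner product, converges smoothly to the model space $\mathcal V_\infty$. The model space contains all Killing fields of $\mathcal C$.

By (4.2), the tensors $\mathcal L_Vg$ with $V\in\mathcal V_1$ have order at most $0$. So any sequence of them that is bounded in $L^2(\Omega)$ subconverges smoothly to a tensor $c(\xi)\Pi+Y\Pi+B$ as in Lemma 4.2(c). For the same reason, when $j$ is large, $E(V)=0$ implies that $V$ is Killing at all times. Such a field is independent of time.

**Claim.** *If $V$ is the $L^2(\Omega)$-projection of a vector field $X$ onto $\mathcal V_1$, then $E(V)\le CE(X)$ for large $j$.*

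Suppose instead that $E(V_j)=1$ and $E(X_j)\to0$. The field $Z_j=V_j-X_j$ is orthogonal to $\mathcal V_1$. Since $\mathcal V_\infty$ contains the Killing fields, Korn's inequality bounds $Z_j$ in $H^1(\Omega)$. A weak limit $Z$ is orthogonal to $\mathcal V_\infty$ and satisfies
$$\mathcal L_Zg=c(\xi)\Pi+Y\Pi+B\ne0.$$
Integrating the spherical trace over each sphere gives $c=0$. By Lemma 4.2(a), $Y\Pi+B$ is the Lie derivative of $g$ along an element of $\mathcal V_\infty$. Hence $Z\in\mathcal V_\infty$, so $Z=0$. This contradiction proves the claim.

Choose an orthonormal basis of $\mathcal V_1$ that diagonalizes $E^2$, with values $\sigma_1\le\sigma_2\le\cdots$ of $E$. After passing to a subsequence, it converges to a basis $V_1,V_2,\dots$ of $\mathcal V_\infty$. Let $l$ be minimal such that the rotations $\mathfrak{so}(m+1)$ lie in $\operatorname{span}(V_1,\dots,V_l)$. Then $\sigma:=\sigma_l\to0$.

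Suppose $\sigma>0$ along a subsequence. Each rotation is a limit of fields $X_j\in\mathcal V_1$ with $E(X_j)=O(\sigma)$. After subtracting $\sigma$ times a conformal field, we may assume that $\sigma^{-1}\mathcal L_{X_j}g_j$ converges smoothly to a rotation-invariant tensor $c(\xi)\Pi+B$. For two such sequences,
$$\mathcal L_{[X_j,X_j']}g_j=\mathcal L_{X_j}\mathcal L_{X_j'}g_j-\mathcal L_{X_j'}\mathcal L_{X_j}g_j=o(\sigma).$$
Brackets span $\mathfrak{so}(m+1)$. By the claim, every rotation is therefore a limit of elements of $\mathcal V_1$ with $E=o(\sigma)$. It then lies in $\operatorname{span}(V_1,\dots,V_{l-1})$, contradicting the minimality of $l$.

So $\sigma=0$ for large $j$, and every rotation is a limit of Killing fields of the flow. The Killing algebra $\mathfrak g$ of the flow thus subconverges, together with its bracket, to an algebra containing $\mathfrak{so}(m+1)$. Semisimple subalgebras are stable under perturbation of the bracket [PR]. Hence $\mathfrak g$ contains copies of $\mathfrak{so}(m+1)$ that converge to the standard one.

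These integrate to isometric actions of $\operatorname{Spin}(m+1)$. By the rigidity of compact group actions [GK], for large $j$ the action is conjugate to the standard one on an invariant open set. It therefore descends to $SO(m+1)$ and has principal orbit $S^m$. ∎

## 7. Dimensions four and five

**Lemma 7.1.** *Let $Z^4$ be a noncompact nonflat shrinker with $\operatorname{Rm}\ge0$ whose precompact open subsets embed smoothly in $\mathbb R^4$. Then $Z$ is $\mathbb R\times(S^3/\Gamma)$ or $\mathbb R^2\times S^2$.*

*Proof.* The manifold $Z$ is an orientable quotient of $\mathbb R\times S^3$ or $\mathbb R^2\times S^2$. The group acts orthogonally on the first factor and freely on the sphere. In the first case it preserves the orientation of $S^3$, so it acts trivially on $\mathbb R$.

In the second case, a nontrivial element is the antipodal map times a reflection of $\mathbb R^2$. Then $Z$ contains an $\mathbb{RP}^2$ with a nowhere vanishing normal field. But every $\mathbb{RP}^2\subset\mathbb R^4$ has normal Euler number $\pm2$, by the Whitney–Massey theorem [M]. ∎

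*Proof of Corollary C.* Suppose the universal cover does not split off a line, so that $\operatorname{Ric}>0$. By [N], it is the product of its soul and a manifold diffeomorphic to Euclidean space. If the soul were not a point, the second factor would be a noncompact two-dimensional κ-solution, and none exists [P]. So the cover is diffeomorphic to $\mathbb R^4$.

By Lemma 7.1 the cover is cylindrical, and Theorem A applies. By [D, Theorem 1.5], a four-dimensional noncollapsed steady soliton with $\sec\ge0$ and $\operatorname{Ric}>0$ is Bryant's or one of Lai's. If the cover splits off a line, the other factor is classified by [Br2, BDS]. ∎

*Proof of Corollary E.* Theorem D gives existence for $n\ge6$. For $n\le4$, nonexistence follows from [P, Br1] and Corollary C.

Let $n=5$, and normalize $R+|\nabla f|^2=1$. The caloric function $u_0=\Phi_t^*f+t-f(o)$ blows down to a linear function with unit gradient. So the asymptotic shrinker is $\mathbb R\times Z^4$, and the rescaled level sets $\Sigma_r=\{u_0(\cdot,-r^2)=0\}$ converge to $Z$.

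If $Z$ is compact, Lemma 5.1 applies. If $Z$ is noncompact, Lemma 7.1 applies, because the level sets are diffeomorphic to $S^4$ or $\mathbb R^4$. Theorem A then gives the decay. ∎

## 8. Proof of Theorem D

### The initial metric

Write $y=(y_1,\dots,y_k)\in\prod\mathbb R^{m_i+1}$. Give $\mathbb R^k$, with coordinates $s_i$, the inner product $A^{-1}$. Let $g_0$ be the induced metric on
$$M=\{(y,s):s_i=\tfrac12|y_i|^2\text{ for all }i\}\subset\mathbb R^n\times\mathbb R^k.$$
The normals $N_i=\nabla(s_i-\frac12|y_i|^2)$ have Gram matrix $A+\operatorname{diag}(|y_i|^2)$. This matrix is positive definite with nonpositive off-diagonal entries. Its inverse $S$ therefore has nonnegative entries, and $S$ is bounded.

Put $E_i=|dy_i|^2$ and $B_i=\sum_jS_{ij}E_j\ge0$. The second fundamental form is $\sum B_iN_i$. By the Gauss equation,
$$\operatorname{Rm}(X,Y,Y,X)=\sum_{i,j}S_{ij}\big(E_i(X,X)E_j(Y,Y)-E_i(X,Y)E_j(X,Y)\big).$$
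So $\operatorname{Rm}$ is a nonnegative combination of Kulkarni–Nomizu products of nonnegative forms. It is therefore nonnegative and bounded.

For a unit vector $e$ tangent to an orbit of $O(m_j+1)$, the formula reads
$$\operatorname{Rm}(X,e,e,X)=B_j(X,X)-S_{jj}\langle X,e\rangle^2.$$
Summing over orthonormal bases of these orbits gives $\operatorname{Ric}\ge\sum(m_j-1)B_j$. Taking the full trace gives $\operatorname{Ric}\le\sum(\operatorname{tr}E_j)B_j$. Hence, with $\vec H$ the mean curvature vector,
$$\sum B_j\le\operatorname{Ric}\le n\sum B_j,\qquad R\ge\sum S_{ij}\ge n^{-2}|\vec H|^2.\tag{8.1}$$
The functions $b_i=(A^{-1}s)_i$ satisfy $db_i(N_j)=\delta_{ij}$ in the ambient space. On $M$ they therefore satisfy
$$\nabla^2b_i=B_i,\qquad\langle\nabla b_i,\nabla b_j\rangle=(A^{-1}-S)_{ij}.$$

The Michael–Simon inequality [MS] and (8.1) give
$$\|\varphi\|_{L^{2n/(n-2)}}^2\le C\int(|\nabla\varphi|^2+R\varphi^2).$$
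So Perelman's entropy satisfies $\inf_\tau\mu(g_0,\tau)>-\infty$. By its monotonicity, the bounded-curvature Ricci flow starting at $g_0$ is κ-noncollapsed at all scales, with κ independent of time. This flow is $G$-invariant and has $\operatorname{Rm}\ge0$.

### Estimates for all time

Let $u_i$ be the caloric function with initial value $b_i$, and put $u=\sum u_i$. Since $\mathcal P$ preserves nonnegativity,
$$\nabla^2u_i\ge0,\qquad\nabla^2u\le\operatorname{Ric}\le n\nabla^2u.\tag{8.2}$$
Recall that $\Box R=2|\operatorname{Ric}|^2$ and $\Box|\nabla u|^2=-2|\nabla^2u|^2$. So $R+n^2|\nabla u|^2$ is a subsolution of the heat equation. Hence $R\le C$, and the flow exists for all time.

The matrix $\mathsf D=A^{-1}-(\langle\nabla u_i,\nabla u_j\rangle)$ starts at $S$ and satisfies $\Box\mathsf D_{ij}=2\langle\nabla^2u_i,\nabla^2u_j\rangle$. By (8.1), (8.2) and the maximum principle,
$$\mathsf D\text{ is positive semidefinite},\qquad\mathsf D_{ii}\le R.\tag{8.3}$$
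So there is $c_0>0$ such that the $\nabla u_i$ are uniformly independent wherever $R\le c_0$. At a point with $y_i=0$, the vectors fixed by the isotropy group span at most $k-1$ dimensions. Therefore
$$R\ge c_0\quad\text{on the fixed set of each }O(m_i+1),\text{ at all times}.\tag{8.4}$$

Away from these sets, the metric is a multiply warped product over a $k$-dimensional base. Let $\phi_i$ be the radii of the spheres. Put $w_i=\phi_i^2/2$ and $W_i=\sum_jA_{ij}u_j$, and let $o$ be the origin. We claim that, uniformly in time,
$$|W_i(x,t)-W_i(o,t)-w_i(x,t)|\le C\log(2+d_t(o,x)).\tag{8.5}$$

The Ricci flow equation gives $\Box\log\phi_i=-(m_i-1)\phi_i^{-2}$. So the function $e=W_i-w_i-(m_i-1)t$ vanishes initially and satisfies $\Box e=q$, where $q=2|\nabla\phi_i|^2$. Nonnegative curvature gives $q\le2$. In particular,
$$\Lambda=1+\sup_{M\times[0,T]}|\nabla w_i|$$
is finite for each $T$.

By (8.2), $0\le\langle\nabla u_j,\nabla\log\phi_i\rangle\le R$ for all $j$. So $|\nabla\log\phi_i|\le CR$ where $R\le c_0$. Since $q=2|\nabla w_i||\nabla\log\phi_i|$, it follows that $q\le C\min(1,\Lambda R)$ everywhere.

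For dyadic $\lambda$, let $e_\lambda$ be the part of $e=\int_0^tP_{s,t}q\,ds$ with $\lambda\le t-s\le2\lambda$. We use the inequalities
$$2(t-s)|\nabla P_{s,t}q|^2\le P_{s,t}(q^2),\qquad\int_0^{t-\lambda}P_{s,t}(R^2)\,ds\le\tfrac n2P_{t-\lambda,t}R\le C/\lambda.$$
The first follows from Bochner's formula, and the second from $\Box R\ge2R^2/n$ and (2.2). They give
$$|\nabla e_\lambda|^2\le C\min(\lambda,\Lambda^2/\lambda).$$
Summing over $\lambda$ yields $|\nabla e|\le C\sqrt\Lambda$. Thus $\Lambda\le C+C\sqrt\Lambda$, so $\Lambda$ is bounded independently of $T$.

We now have $0\le e_\lambda\le C\min(\lambda,1)$ and $|\nabla e_\lambda|\le C\lambda^{-1/2}$. Using the first bound for $\lambda\le1+d_t^2(o,x)$ and the second for larger $\lambda$ proves (8.5).

### The limit

Choose $t_j\to\infty$ with $R(o,t_j)\to\limsup_{t\to\infty}R(o,t)\ge c_0$. The flows based at $(o,t_j)$ subconverge equivariantly to an eternal κ-solution, which we again call $M$. The functions $w_i$ and $u_i-u_i(o,t_j)$ also converge, and (8.2)–(8.5) persist. By the choice of $t_j$, the limit satisfies $\partial_tR(o,0)=0$.

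The limit has $\operatorname{Ric}>0$. Otherwise, at all sufficiently negative times, its universal cover would have a flat factor whose tangent space at $o$ contains some summand $\mathbb R^{m_i+1}$. The group $O(m_i+1)$ would act trivially on the complementary factor. Then (8.4) would give $R\ge c_0$ everywhere at those times, contradicting (2.2).

Thus $u$ is strictly convex with a minimum at $o$, and $M$ is equivariantly diffeomorphic to $\mathbb R^n$.

We now use Hamilton's rigidity argument [H2], in the form given in [CH]. Let $V$ minimize the Harnack expression
$$Z=\tfrac12\partial_tR+\langle\nabla R,V\rangle+\operatorname{Ric}(V,V).$$
Then $Z\ge0$ and
$$\Box Z\ge2R^{ij}(\nabla_lV_i-R_{li})(\nabla_lV_j-R_{lj}).$$
Since $Z(o,0)=0$, the strong maximum principle gives $\nabla V=\operatorname{Ric}$ for $t\le0$. So $M$ is a steady gradient soliton. It remains to verify the four properties.

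**Property 1.** This follows from (8.4), because the fixed sets are unbounded when $k\ge2$.

**Property 2.** By (8.2) and (8.3), the $u_i$ blow down to linear functions with Gram matrix $A^{-1}$. So the asymptotic shrinker is $\mathbb R^k\times N$, where $N$ is the limit of the components of the fibers of $W$ through the centers. By dimension, these components are $G$-orbits, which are products of round spheres. They have diameter $O(\sqrt\tau)$ at time $-\tau$, because $G$ maps centers of $(o,0)$ to centers. Hence $N=\prod S^{m_i}$.

**Property 3.** By (8.3), $W$ is 1-Lipschitz as a map to $(\mathbb R^k,A^{-1})$. Let $x,y\in B_0(o,D\sqrt\tau)$ have centers $x',y'$ at time $-\tau$. Since $W$ is caloric, (2.3) and Property 2 give, for $\tau\ge\tau(D)$,
$$\begin{aligned}d_0(x,y)&\le d_{-\tau}(x',y')+C\sqrt\tau\\&\le|W(x',-\tau)-W(y',-\tau)|+C\sqrt\tau\\&\le|W(x,0)-W(y,0)|+C\sqrt\tau,\end{aligned}$$
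with $C$ independent of $D$. So $W(\cdot,0)$ embeds the asymptotic cone isometrically. By (8.5), the image lies in the orthant.

Conversely, let $v$ be a unit vector in the orthant. The function $\langle v,W\rangle=\sum v_iu_i$ is convex. All time slices are isometric, so $\inf R(\cdot,0)=0$ by (2.2). By (8.3), the gradient of this function has norm arbitrarily close to $1$ at suitable points. Along the unit speed geodesic $\gamma$ in such a gradient direction, $W(\gamma(s))/s$ is eventually close to $v$. So the image is the whole orthant.

**Property 4.** Suppose $M=M_1\times M_2$ is a nontrivial product. The identity component of $G$ preserves the factors, so $T_oM_1=\bigoplus_{i\in I}\mathbb R^{m_i+1}$ for some set $I$. Then $w_j=0$ on $M_1$ for $j\notin I$, and $w_i=0$ on $M_2$ for $i\in I$.

By (8.5), the asymptotic cones of the two factors lie in complementary coordinate subspaces. They are orthogonal and generate the orthant, so $A$ is reducible.

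If $A$ is irreducible, $M$ therefore has irreducible holonomy. It is not Einstein, by Myers' theorem. Berger's theorem then leaves only $SO(n)$ and $U(n/2)$. In the second case, the complex structure at $o$ would commute with $SO(m_1+1)$ and so preserve $\mathbb R^{m_1+1}$. This is impossible, because for $m_1\ge2$ only real scalars commute with that representation.

So the holonomy is $SO(n)$. By the strong maximum principle [H1], the image of $\operatorname{Rm}$ is the holonomy algebra. Hence $\operatorname{Rm}>0$. ∎
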